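# Positive operators without invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a positive operator on $\ell^1$ that has no non-trivial closed invariant subspace, over the real and over the complex scalars. This answers the invariant subspace problem for positive operators in the negative. The construction works on every separable non-reflexive Banach lattice with order continuous norm, including $c_0$ and $L^1[0,1]$, and on every separable Banach lattice containing $\ell^1$ as a sublattice. Positivity comes from adjoining dominant Perron–Frobenius eigenvalues and changing coordinates.

## 1. Introduction

An operator is *transitive* if its only closed invariant subspaces are $\{0\}$ and the whole space. An operator on a Banach lattice is *positive* if it preserves the positive cone. The invariant subspace problem for positive operators, promoted by Abramovich, Aliprantis and Burkinshaw [2], asks:

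> Does every positive operator on an infinite-dimensional separable Banach lattice have a non-trivial closed invariant subspace?

### Previous results

The answer is yes for several classes of operators.

* On $C(K)$, the adjoint of every positive operator has an eigenvector (M. Krein; see [2]).
* A positive operator whose essential spectral radius is smaller than its spectral radius has a positive eigenvector (Krein–Rutman, Nussbaum; see [14]).
* A compact quasinilpotent positive operator has a non-trivial closed invariant ideal (de Pagter [11]).
* On $\ell^p$, it suffices that the operator commutes with a non-zero positive operator that is quasinilpotent at a non-zero positive vector [1].
* Lattice homomorphisms on spaces with an unconditional basis have non-trivial closed invariant ideals [6].

Without positivity, transitive operators were constructed by Enflo [5] and by Read, whose examples include $\ell^1$ and $c_0$ [12]. Grivaux and Roginskaya [8] unified and extended Read's constructions. Examples on Hilbert space and on reflexive $L^p$ spaces were announced in December 2026 (see [15, 16]). We do not use them.

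To my knowledge, none of these constructions yields a positive operator. Troitsky [14] showed that the modulus of Read's quasinilpotent operator has a positive eigenvector. Kitover and Wickstead [9] found positive operators without non-trivial closed invariant *sublattices*. The problem is recorded as open in [6, 13], and as open even for $\ell^1$ in [7, 14].

### New results

**Theorem A.** *Let $X$ be a separable real Banach lattice satisfying one of the following conditions.*

* (a) *$X$ has a closed sublattice that is lattice isomorphic to $\ell^1$.*
* (b) *$X$ is non-reflexive and has order continuous norm.*
* (c) *$X=C_0(\Omega)$, where $\Omega$ is a non-compact, second countable, locally compact Hausdorff space.*

*Then there is a positive operator $P$ on $X$, with $\sigma(P)\subset[0,1]$, such that $P$ and its complexification are transitive.*

This covers $\ell^1$, $c_0$, $L^1[0,1]$ and every non-reflexive space ordered by a $1$-unconditional basis. By Krein's theorem, non-compactness is necessary in (c), and order continuity cannot simply be dropped from (b). The method does not apply to reflexive lattices.

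**Corollary B.** *There is an absorbing continuous-time Markov chain on $\mathbb N$, with bounded rates, such that for every $t>0$ all transition probabilities $p_t(i,j)$ are strictly positive and $\mu\mapsto\mu p_t$ is transitive on $\ell^1$.*

### The idea

Castro, Lamb, Olicón-Méndez and Rasmussen [4] regard the kernel of an absorbing Markov chain as a positive operator on a Banach lattice. They split it into a dominant Perron–Frobenius part, which gives the quasi-stationary measure, and a signed remainder of smaller spectral radius.

A similar splitting appears in our construction. We prescribe the remainder to be a small signed perturbation of a positive operator, and adjoin one dominant eigenvalue. A change of coordinates close to the identity then makes the result positive (Lemma 2). This lets us make arbitrary small signed corrections at each stage of an induction.

Each correction leaves behind a Perron eigenvector. Later stages remove it, by approximating prescribed vectors and functionals with generalized eigenvectors for the eigenvalue $0$ (Lemma 3).

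Lemma 2 is related to Brauer's rank-one perturbation of matrices [3]. The reservoirs in Section 4 and the dichotomy in Section 5 are modelled on Read's "(a)-intervals" and his large-coordinate argument [12, 8]. The proofs use only textbook results.

## 2. Coordinates

All operators are real and are extended to the complexification $X_{\mathbb C}$, where norms and spectra are computed. For a functional $y$ we write $yT=y\circ T$. The operator $\xi\mapsto y(\xi)x$ is denoted $x\otimes y$. An operator is *algebraic* if a non-zero polynomial annihilates it. Finite-rank perturbations of algebraic operators are algebraic.

**Proposition 1.** *Let $X$ be as in Theorem A. There are $Z\in\{\ell^1,c_0\}$ and positive operators $J:Z\to X$, $L:X\to Z$ with $LJ=I$ and the following properties. Let $e_i$ be the image under $J$ of the $i$-th unit vector, and let $e_i^*(x)=(Lx)_i$.*

* (C1) *There is a dense sequence $(d_l)$ in $X$ such that, for each $l$, $e_i^*(|d_l|)=0$ for all but finitely many $i$.*
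* (C2) *There is a point-separating sequence $(y_l)$ in $X^*$ such that, for each $l$, $|y_l|(e_i)=0$ for all but finitely many $i$.*

For $X=\ell^1$ or $c_0$, take $J=L=I$ and finitely supported $d_l,y_l$. A reader interested only in these spaces can skip the proof.

*Proof.* (a) Let $(f_i)$ be a disjoint positive sequence equivalent to the basis of $\ell^1$. Extending the sum functional and taking its modulus gives $\psi\ge0$ with $\psi(f_i)\ge1$. By separability, some $u\ge0$ generates a dense ideal.

Disjointness gives $\sum_i\psi(f_i\wedge tu)\le t\psi(u)$ for every $t>0$. After passing to a subsequence we may therefore assume $\psi(f_i\wedge2^iu)\le\frac12$. The vectors $e_i=(f_i-2^iu)^+$ are then bounded and disjoint, and $\psi(e_i)\ge\frac12$.

For a functional $y\ge0$ and a vector $v\ge0$, the formula $y^v(x)=\sup_{t>0}y(x\wedge tv)$, $x\ge0$, defines a functional with $0\le y^v\le y$. It equals $y$ on the ideal generated by $v$ and vanishes on vectors disjoint from $v$. Put $e_i^*=\psi^{e_i}/\psi(e_i)$. Since $\sum_i\psi^{e_i}\le\psi$, we obtain $J$ and $L$ with $Z=\ell^1$.

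The vectors $u_n=(u-\sum_{i\ge n}2^{-i}f_i)^+$ increase and converge in norm to $u$, and $u_n$ is disjoint from $e_i$ for $i\ge n$. The union of the ideals generated by the $u_n$ is dense, which gives (C1).

Choose positive functionals $\psi_l$ that separate points. Then $\psi_l^{u_n}\to\psi_l$ pointwise as $n\to\infty$. So the countable family $(\psi_l^{u_n})_{l,n}$ gives (C2).

(b) A non-reflexive Banach lattice has a sublattice isomorphic to $\ell^1$ or $c_0$ (Lozanovskii; see [10, §2.4]). By (a), we may assume there is a normalized disjoint positive sequence $(e_i)$ equivalent to the basis of $c_0$.

Let $Q_i$ be the band projection onto the band generated by $e_i$. By order continuity, $\sum_iQ_i$ converges strongly. Choose $\psi_i\ge0$ with $\|\psi_i\|=\psi_i(e_i)=1$ and put $e_i^*=\psi_iQ_i$. This gives $J$ and $L$ with $Z=c_0$. The band projections $I-\sum_{i\ge n}Q_i$ tend strongly to $I$. Applying them to a dense sequence, and their adjoints to a separating sequence, gives (C1) and (C2).

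(c) Choose distinct points $\omega_i$ leaving every compact set, and disjoint $e_i\in C_c(\Omega)$ with $0\le e_i\le1=e_i(\omega_i)$. Take $Z=c_0$ and $e_i^*(f)=f(\omega_i)$. Choose the $d_l$ in $C_c(\Omega)$, and let the $y_l$ be the evaluations along a dense sequence of points. ∎

Fix these data and a constant $C\ge\max(1,\|J\|,\|L\|,\|J\|\|L\|)$.

### Fresh states and old objects

During the construction we maintain an infinite set $F\subset\mathbb N$ of *fresh* indices. It starts as $\mathbb N$ and only shrinks. We call

* a vector $x$ *old* if $e_i^*(|x|)=0$ for all $i\in F$;
* a functional $y$ *old* if $|y|(e_i)=0$ for all $i\in F$;
* an operator $K$ *old* if $Kx$ and $yK$ are old for all $x\in X$ and $y\in X^*$.

On $\ell^1$ and $c_0$, "old" just means "supported outside $F$".

Old vectors form a closed ideal. Old functionals form a weak\*-closed ideal, namely the annihilator of the order intervals $[-e_i,e_i]$, $i\in F$. Hence old operators form an algebra that is closed under strong limits and contains $x\otimes y$ for old $x,y$. If $K$ is old and $\lambda\ne0$ is a real point of its resolvent set, then
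$$(\lambda-K)^{-1}-\lambda^{-1}=\lambda^{-1}K(\lambda-K)^{-1}=\lambda^{-1}(\lambda-K)^{-1}K$$
is old.

Old objects remain old when $F$ shrinks. An object is *almost old* if deleting finitely many indices from $F$ makes it old. All $d_l$ and $y_l$ are almost old.

To *take a state* means to remove an index $i$ from $F$ and use the pair $g=e_i$, $g^*=e_i^*$. Both become old. We will constantly use that
$$g^*(x)=0,\qquad y(g)=0,\qquad Kg=0,\qquad g^*K=0\tag{1}$$
for all $x,y,K$ that were old before the state was taken.

We modify operators in two ways. A *$(\mu,\delta)$-chain* on distinct states $g_0,\dots,g_{h-1}$, where $\mu\ge0$ and $\delta>0$, is the positive operator
$$\mu\sum_{j<h}g_j\otimes g_j^*+\delta\sum_{j<h-1}g_{j+1}\otimes g_j^*.$$
A *correction of cost at most $\kappa$* is a finite sum $\sum_lu_l\otimes\psi_l$, with $u_l,\psi_l$ old and
$$\sum_l(\|u_l\|\|\psi_l\|)^{1/2}\le\kappa .$$
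Its norm is at most $\kappa^2$.

## 3. Two lemmas

**Lemma 2 (restoring positivity).** *Given $0<s<\rho\le1$ and $M,\varepsilon>0$, there is $\eta>0$, depending only on these numbers and $C$, with the following property.*

*Let $P\ge0$ be old, with $r(P)<s$ and $\|(s-P)^{-1}\|\le M$. Let $\Delta$ be a correction of cost at most $\eta$. Take a new state $e$. Then there is an invertible $S$ such that $S-I$ is old, $\|S-I\|<\varepsilon$, and*
$$S\,(P+\Delta+\rho\,e\otimes e^*)\,S^{-1}\ge0 .$$

*Proof.* Write $\Delta=\sum u_l\otimes\psi_l$, rescaled so that $\|u_l\|=\|\psi_l\|$. Put $a_0=\sum|u_l|$ and $\beta=\sum|\psi_l|$. Both have norm at most $\eta$, and $\pm\Delta\le a_0\otimes\beta$. Let
$$a=\sum_{n\ge0}s^{-n}P^na_0,\qquad A=P+\Delta .$$
Then $a\ge a_0$, $Pa\le sa$ and $\|a\|\le M\eta$. Consequently
$$A+a\otimes\beta\ge0,\qquad Aa\le(s+\beta(a))\,a .\tag{2}$$

Require $2M\eta^2\le\rho-s$. By positivity $\|(\rho-P)^{-1}\|\le M$, and $M\|\Delta\|\le\frac12$. So $b=\beta(\rho-A)^{-1}$ exists and $\|b\|\le2M\eta$.

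The objects $A,a,\beta,b$ were old before $e$ was taken, so (1) applies to them. In particular $U=I-e\otimes b$ and $V=I+a\otimes e^*$ have inverses $I+e\otimes b$ and $I-a\otimes e^*$. Since $b(\rho-A)=\beta$,
$$U(A+\rho\,e\otimes e^*)U^{-1}=A+\rho\,e\otimes e^*+e\otimes\beta .$$
Conjugating this by $V$ gives
$$(A+a\otimes\beta)+e\otimes\beta+(\rho-\beta(a))\,e\otimes e^*+\big((\rho-\beta(a))a-Aa\big)\otimes e^* .$$
All four terms are positive, by (2) and $2\beta(a)\le\rho-s$.

Take $S=VU$. Then $S-I$ is old, and $\|S-I\|\le(1+CM\eta)(1+2CM\eta)-1$. This is less than $\varepsilon$ for small $\eta$. ∎

In the next lemma, "previously old" means old before the lemma is applied.

**Lemma 3 (transport to the eigenvalue $0$).** *Let $T$ be old and algebraic, with $\sigma(T)\subset[0,r]$. Let $\delta,\varepsilon>0$.*

(a) *Given an old vector $x$, one can take finitely many states and find an operator $T'=T+B+\Delta$ and an old vector $x'$ such that:*

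1. *$B$ is a sum of $(\mu,\delta)$-chains, with various $\mu\in[0,r]$, on disjoint sets of the new states; $\Delta$ is a correction of cost at most $\varepsilon$; and $T'$ is algebraic with $\sigma(T')\subset[0,r]$.*
2. *$\|x'-x\|\le\varepsilon$, and $T'^{\,n}x'=0$ for some $n$.*
3. *$T'\xi=T\xi$ for every previously old vector $\xi$.*
4. *$\varphi T'=\varphi T$ and $\varphi(x')=0$ for every previously old functional $\varphi$ that vanishes on all $T^nx$, $n\ge0$.*

(b) *Given an old functional $y$, one can find $T'$ as in item 1 and an old functional $y'$ such that:*

* *$\|y'-y\|\le\varepsilon$, and $y'T'^{\,n}=0$ for some $n$;*
* *$\varphi T'=\varphi T$ for every previously old functional $\varphi$;*
* *$T'\xi=T\xi$ and $y'(\xi)=0$ for every previously old vector $\xi$ on which all $yT^n$, $n\ge0$, vanish.*

*Proof.* (a) We first describe one move. Suppose $(T-\lambda)^nx=0$ with $0<\lambda\le r$. Put $\mu=\max(\lambda-\delta/2,0)$ and fix $\alpha>0$. Take states $g_0,\dots,g_{h-1}$, let $B_0$ be the $(\mu,\delta)$-chain on them, and set
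$$T'=T+B_0+u\otimes g_{h-1}^*,\qquad u=\alpha^{-1}\delta^{1-h}(T-\mu)^hx .$$
The binomial formula gives $\|(T-\mu)^hx\|=O(h^n(\delta/2)^h)$. So $u\to0$ as $h\to\infty$.

By (1), $T'$ agrees with $T$ on vectors that were old before the move. Also $(T'-\mu)^hg_0=\delta^{h-1}u$. Therefore
$$(T'-\mu)^h(x-\alpha g_0)=0 .$$
The move replaces $x$ by $x-\alpha g_0$. Choosing first $\alpha$ small and then $h$ large makes both the displacement and the cost arbitrarily small.

The operator $T'$ is algebraic, so its spectrum consists of eigenvalues. It agrees with $T$ on the invariant subspace $\bigcap_j\ker g_j^*$, and its only eigenvalue on the quotient is $\mu$. Thus $\sigma(T')\subset\sigma(T)\cup\{\mu\}$.

A general $x$ is a finite sum of generalized eigenvectors, each of the form $p(T)x$ with $p$ a real polynomial. Treat these one after another. Each reaches the eigenvalue $0$ after at most $\lceil2r/\delta\rceil$ moves. A move does not change the orbits of the other summands, since those orbits are old. The total number of moves is bounded in advance, so items 1–3 follow.

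For item 4, let $Y$ be the span of the original orbit $\{T^nx\}$ and the states taken so far. By induction, $Y$ is invariant under the current operator, contains the current summands, and contains the range of every modification. The functionals in item 4 vanish on $Y$.

(b) Interchange vectors and functionals. The move now adds the chain on $g_{h-1},\dots,g_0$, in that order, and the correction $g_{h-1}\otimes\alpha^{-1}\delta^{1-h}y(T-\mu)^h$. It replaces $y$ by $y-\alpha g_0^*$. The rest of the proof is the same. ∎

### Where non-reflexivity enters

Given distinct states $(g_n)_{n\ge m}$, define
$$\begin{aligned}z_n&=g_n,&\zeta_n&=g_n^*&&\text{if }Z=\ell^1,\\ z_n&=g_m+\dots+g_n,\quad&\zeta_n&=g_n^*-g_{n+1}^*\quad&&\text{if }Z=c_0.\end{aligned}\tag{3}$$
In both cases $(z_n,\zeta_n)$ is a biorthogonal system, and
$$\|z_n\|\le C,\qquad\sum_n\zeta_n(x)\ \text{ converges for every }x.\tag{4}$$
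If $(z_n')$ is formed in the same way from states $(g_n')_{n\ge m}$, then
$$\sum_n\zeta_n(x)z_n'=\sum_ng_n^*(x)g_n',\tag{5}$$
and both series converge in norm. For $Z=c_0$, the partial sums up to $n$ differ by $g_{n+1}^*(x)z_n'$, which tends to $0$.

## 4. The construction

Let $\rho_m=1-2^{-m}$. Let $(t_m)_{m\ge1}$ be a sequence of the vectors $d_l$ in which each occurs infinitely often. Start with $T_0=0$ and $S_0=I$.

Stage $k$ will create a *reservoir*. It consists of a number $\delta_k>0$, an integer $N_k\ge1$, distinct states $g_{k,n,j}$ and old vectors $v_{k,j}$, for $n\ge k$ and $0\le j<N_k$. For fixed $k,j$, form $z_{k,n,j}$ and $\zeta_{k,n,j}$ from $(g_{k,n,j})_{n\ge k}$ by (3). Put
$$w_{k,n,j}=v_{k,j}+z_{k,n,j},\qquad R_k=\delta_k\sum_{n\ge k}\ \sum_{j<N_k-1}g_{k,n,j+1}\otimes g_{k,n,j}^* .$$
We use the conventions $w_{k,n,N_k}=0$ and $\zeta_{k,n,-1}=0$. By (4) and (5),
$$\sum_n\zeta_{k,n,j}(x)\,w_{k,n,j}\quad\text{converges for all }x,k,j.\tag{6}$$

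For $p\in\{m,m+1\}$, say that an operator $T$ satisfies $\mathrm{Rel}(m,p)$ if the pairs $(w_{k,n,j},\zeta_{k,n,j})$ with $k\le m$ and $n\ge p$ form a biorthogonal system and satisfy
$$Tw_{k,n,j}=\delta_kw_{k,n,j+1},\qquad\zeta_{k,n,j}T=\delta_k\zeta_{k,n,j-1}.$$
In that case the strongly convergent sum
$$\Pi_{m,p}=\sum_{k\le m}\ \sum_{j<N_k}\ \sum_{n\ge p}w_{k,n,j}\otimes\zeta_{k,n,j}$$
is a bounded old projection that commutes with $T$.

**Induction hypothesis after stage $m$.**

* $T_m$ is old and algebraic, $\sigma(T_m)\subset[0,\rho_m]$, and $T_m$ satisfies $\mathrm{Rel}(m,m+1)$.
* $T_m-\sum_{k\le m}R_k$ has finite rank.
* $S_m$ is invertible, $S_m-I$ is old, and $P_m:=S_mT_mS_m^{-1}\ge0$.

Stage $m$ also produces a tolerance $\tau_m>0$ for the later stages.

We now carry out stage $m\ge1$. The letter $T$ denotes the current operator, initially $T_{m-1}$. Throughout Steps 1–4 it remains old and algebraic, with spectrum in $[0,\rho_{m-1}]$.

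### Step 0: parameters

Put $\varepsilon_m=2^{-m}\min(1,\tau_1,\dots,\tau_{m-1})$. Choose $0<\delta_m\le2^{-m-2}$ with $C\delta_m\le\varepsilon_m/2$. Let $\eta$ be given by Lemma 2 for
$$s=\rho_{m-1}+2^{-m-1},\quad\rho=\rho_m,\quad M=\|(s-P_{m-1})^{-1}\|+2^{m+2}C,\quad\varepsilon=2^{-m-1}.$$
Choose $\kappa>0$ with
$$\kappa^2\le\varepsilon_m/2,\qquad\kappa\,(\|S_{m-1}\|\|S_{m-1}^{-1}\|)^{1/2}\le\eta .$$

Steps 1, 3 and 4 make $m+2$ corrections in all, each of cost at most $\kappa/(m+2)$. Lemma 3 is always applied with $r=\rho_{m-1}$, $\delta=\delta_m$ and $\varepsilon=\min(2^{-m},\kappa/(m+2))$.

### Step 1: the target vector

Shrink $F$ so that $t_m$ is old, and put $t_m'=(I-\Pi_{m-1,m})t_m$. The functionals $\zeta_{k,n,j}$ with $k<m\le n$ vanish on the orbit of $t_m'$.

Apply Lemma 3(a) to $t_m'$. By items 3 and 4, the new $T$ still satisfies $\mathrm{Rel}(m-1,m)$. We obtain an old vector $v$ and an integer $N_m\ge1$ with
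$$\|v-t_m'\|\le2^{-m},\qquad T^{N_m}v=0,\qquad\Pi_{m-1,m}v=0 .$$

### Step 2: the new reservoir

Put $v_{m,j}=2^m\delta_m^{-j}T^jv$. Take the states $g_{m,n,j}$, leaving $F$ infinite, and add $R_m$ to $T$. The operator $R_m$ is a sum of $(0,\delta_m)$-chains. It is nilpotent, and both its products with the previous $T$ vanish.

The new $T$ satisfies $\mathrm{Rel}(m,m)$. Indeed, the shift relations follow from (1) and the definitions. Biorthogonality follows from (1), (3) and $\Pi_{m-1,m}T^jv=0$. Moreover, by (4),
$$\|2^{-m}w_{m,n,0}-t_m'\|\le(C+1)2^{-m}\qquad(n\ge m).\tag{7}$$

### Step 3: the test functionals

Shrink $F$ so that $y_1,\dots,y_m$ are old. The functionals $y_l(I-\Pi_{m,m})$ vanish on the $T$-invariant span of the $w_{k,n,j}$ with $k\le m\le n$.

Apply Lemma 3(b) to them in turn, for $l=1,\dots,m$. Each application preserves $\mathrm{Rel}(m,m)$ and the orbits of the functionals already obtained. We get old functionals $\varphi_{l,m}$, each annihilated by a power of the resulting $T$, with
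$$\varphi_{l,m}\Pi_{m,m}=0,\qquad\|\varphi_{l,m}-y_l(I-\Pi_{m,m})\|\le2^{-m}.\tag{8}$$

For $1\le k\le m$ define
$$\Phi_{k,m}=\{\varphi_{l,m}:l\le m\}\cup\{\zeta_{k',m,j}:k<k'\le m,\ j<N_{k'}\}.$$

### Step 4: a single Jordan block

Write $\Pi=\Pi_{m,m+1}$ and $N=\max_{k\le m}N_k$. Then $T^N\Pi=0$.

Take $mN$ states and divide them into $m$ groups of size $N$, with spans $V_1,\dots,V_m$. By (1), $T$ vanishes on each $V_k$. Put
$$W_k=\operatorname{span}\{w_{k,m,j}:j<N_k\},\qquad U_0=0,\qquad U_k=U_{k-1}+W_k+V_k .$$
These are invariant subspaces of $\ker\Pi$ on which $T$ is nilpotent, and
$$\dim U_k=\dim(U_{k-1}+W_k)+N.\tag{9}$$
Every $\varphi\in\Phi_{k,m}$ vanishes on $U_k$, satisfies $\varphi\Pi=0$, and is annihilated by a power of $T$.

*Reduction to finite dimension.* By (5),
$$R_k=\delta_k\sum_{j<N_k-1}\sum_{n\ge k}z_{k,n,j+1}\otimes\zeta_{k,n,j}.$$
Also $\zeta_{k,n,j}(I-\Pi)=0$ for $n>m$. Since $T-\sum_{k\le m}R_k$ has finite rank, so does the old operator $A=T(I-\Pi)$.

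Let $\mathcal V$ be the space of almost old vectors in $\ker\Pi$. Let $\mathcal W$ be the space of almost old functionals $y$ with $y\Pi=0$. These spaces contain all $(I-\Pi)d_l$ and all $y_l(I-\Pi)$, respectively. Hence each separates the points of the other.

Consider the finite-dimensional subspaces
$$AX+U_m\subset\mathcal V,\qquad X^*A+\operatorname{span}\Phi_{1,m}\subset\mathcal W .$$
Enlarge the second inside $\mathcal W$ until it separates the points of the first. Then enlarge the first inside $\mathcal V$ until the pairing between them is perfect. Dual bases give a finite-rank projection $E$ with
$$E\Pi=\Pi E=0,\quad EA=AE=A,\quad U_m\subset EX,\quad\varphi E=\varphi\ \ (\varphi\in\Phi_{1,m}).$$
Delete finitely many indices from $F$ so that $E$ is old. Since $T=A+T\Pi$, we have $ET=TE$ and $T^N(I-E)=0$.

Decompose $EX=G\oplus H$ into invariant subspaces, with $T$ nilpotent on $G$ and invertible on $H$. Let $E_0$ be the projection onto $G$ along $H\oplus\ker E$. It is old because $E_0=EE_0E$. We have $U_m\subset G$, and $\varphi E_0=\varphi$ for $\varphi\in\Phi_{1,m}$.

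*The correction.* Refine the chain of invariant subspaces
$$0\subset W_1\subset U_1\subset U_1+W_2\subset U_2\subset\dots\subset U_m\subset G$$
to a complete invariant flag $G_i=\operatorname{span}\{b_1,\dots,b_i\}$, $0\le i\le\nu=\dim G$. In this basis $T|_G$ is strictly upper triangular.

Let $b_i^*$ be the dual basis composed with $E_0$, and put
$$\widetilde T_m=T+t\sum_{i=2}^{\nu}b_{i-1}\otimes b_i^* .$$
Choose $t>0$ so that the cost is at most $\kappa/(m+2)$ and all superdiagonal entries of $\widetilde T_m|_G$ are non-zero. This changes neither the spectrum, nor the action on $\ker E_0$, nor $\mathrm{Rel}(m,m+1)$.

Now $\widetilde T_m|_G$ is a single nilpotent Jordan block. If $\xi\in(G_i)_{\mathbb C}\setminus(G_{i-1})_{\mathbb C}$ and $i\ge N$, then the vectors $\widetilde T_m^{\,n}\xi$, $n\ge N$, span $(G_{i-N})_{\mathbb C}$. With (9) this gives
$$\xi\in G_{\mathbb C}\setminus(U_k)_{\mathbb C}\quad\Longrightarrow\quad W_k\subset\{p(\widetilde T_m)\xi:\ p\in z^N\mathbb C[z]\}.\tag{10}$$

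### Step 5: polynomials

Choose $0<\theta_m\le2^{-m}$ with
$$\theta_m\sum_{k\le m}\sum_{j<N_k}\|w_{k,m,j}\|\le2^{-m}.\tag{11}$$

**Claim.** *There is a finite set $\mathcal Q_m$ of polynomials, each satisfying $q(0)=0$ and $\max_{[0,1]}|q|\le2^{-m}$, with the following property. If $k\le m$, $x\in X_{\mathbb C}$, $\|x\|\le1$ and $\max_{\varphi\in\Phi_{k,m}}|\varphi(x)|\ge\theta_m$, then*
$$\|q(\widetilde T_m)x-2^{-k}w_{k,m,0}\|<2^{-m}\quad\text{for some }q\in\mathcal Q_m.\tag{12}$$

*Proof.* For such $x$, the vector $E_0x$ lies in the compact set
$$\Big\{\xi\in G_{\mathbb C}:\ \|\xi\|\le\|E_0\|,\ \max_{\varphi\in\Phi_{k,m}}|\varphi(\xi)|\ge\theta_m\Big\}.$$
This set is disjoint from $(U_k)_{\mathbb C}$. By (10) and compactness, finitely many $p\in z^N\mathbb C[z]$ suffice to achieve
$$\|p(\widetilde T_m)E_0x-2^{-k}w_{k,m,0}\|<2^{-m}$$
for all such $k$ and $x$. It remains to replace each $p$ by a polynomial $q$ that is small on $[0,1]$ and satisfies $q(\widetilde T_m)=p(\widetilde T_m)E_0$.

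Let $\chi$ be the characteristic polynomial of $\widetilde T_m|_H$. Since $\chi(0)\ne0$, there is a multiple $p_1$ of $\chi$ with $p_1\equiv p\pmod{z^\nu}$. Since $\nu\ge N$, it is divisible by $z^N$. Put
$$q(z)=p_1(z)(1-z^\nu)^n .$$
Then $q(\widetilde T_m)$ equals $p(\widetilde T_m)$ on $G$, and it vanishes on $H$ and on $\ker E$. Because $p_1(0)=0$, we have $\max_{[0,1]}|q|\to0$ as $n\to\infty$. ∎

Let $\mathcal D_m$ be the set of operators $D=\sum_{i\in F}\lambda_i\,e_i\otimes e_i^*$ with all $\lambda_i\in[0,1]$, where $F$ is the current fresh set. For $D\in\mathcal D_m$ we have $\|D\|\le C$ and $D\widetilde T_m=\widetilde T_mD=0$. So for $q\in\mathcal Q_m$,
$$q(\widetilde T_m+D)=q(\widetilde T_m)+q(D),\qquad\|q(D)\|\le C2^{-m}.$$
Furthermore,
$$(\lambda-\widetilde T_m-D)^{-1}=\lambda(\lambda-D)^{-1}(\lambda-\widetilde T_m)^{-1}$$
is bounded uniformly over $D\in\mathcal D_m$ and $\operatorname{dist}(\lambda,[0,1])\ge2^{-m}$.

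Polynomials are uniformly continuous on bounded sets of operators. We can therefore choose $\tau_m>0$ so that every operator $K$ within distance $\tau_m$ of some $\widetilde T_m+D$, $D\in\mathcal D_m$, satisfies
$$\|q(K)-q(\widetilde T_m)\|\le(C+1)2^{-m}\quad(q\in\mathcal Q_m),\qquad\sup_{\lambda\in\sigma(K)}\operatorname{dist}(\lambda,[0,1])\le2^{-m}.\tag{13}$$

### Step 6: restoring positivity

We have $\widetilde T_m=T_{m-1}+B_m+\Delta_m$. Here $\Delta_m$ is a correction of cost at most $\kappa$. The operator $B_m$ is a sum of $(\mu,\delta_m)$-chains with $\mu\le\rho_{m-1}$, on disjoint sets of states taken in this stage. Thus
$$B_m\ge0,\qquad\|B_m^n\|\le C(\rho_{m-1}+\delta_m)^n .$$

By (1), the products of $B_m$ with $P_{m-1}$ and with $S_{m-1}-I$ vanish in both orders. Therefore
$$S_{m-1}\widetilde T_mS_{m-1}^{-1}=(P_{m-1}+B_m)+S_{m-1}\Delta_mS_{m-1}^{-1}.$$
The last term is a correction of cost at most $\eta$. The operator $P_{m-1}+B_m$ is old and positive, its spectral radius is less than $s$, and
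$$\|(s-P_{m-1}-B_m)^{-1}\|\le\|(s-P_{m-1})^{-1}\|+\sum_{n\ge1}s^{-n-1}\|B_m^n\|\le M.$$

Lemma 2 gives a new state $e$ and a similarity $S'$ with $\|S'-I\|<2^{-m-1}$. Put
$$T_m=\widetilde T_m+\rho_m\,e\otimes e^*,\qquad S_m=S'S_{m-1}.$$
By (1), conjugation by $S_{m-1}$ fixes $e\otimes e^*$, so $S_mT_mS_m^{-1}\ge0$. Also by (1), the added term preserves $\mathrm{Rel}(m,m+1)$ and contributes only the eigenvalue $\rho_m$. The induction hypothesis holds, and stage $m$ is complete.

## 5. Proof of Theorem A

### The limit operator

Separate the diagonal parts of the chains to write $T_m-T_{m-1}=D_m+\Gamma_m$. Here $D_m$ is diagonal, with entries in $[0,1]$, on the states taken at stage $m$, and
$$\|\Gamma_m\|\le C\delta_m+\|\Delta_m\|\le\varepsilon_m .$$
Different stages use disjoint sets of states, so $\sum D_m$ converges strongly. Hence $T_m$ converges strongly to a bounded operator $T$.

Since $\|S_mS_{m-1}^{-1}-I\|<2^{-m-1}$, the $S_m$ converge in norm to an invertible operator $S$. The operator
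$$P=STS^{-1}$$
is the strong limit of the $P_m$, and is therefore positive.

For each $m$,
$$T=\widetilde T_m+\Big((T_m-\widetilde T_m)+\sum_{n>m}D_n\Big)+\sum_{n>m}\Gamma_n .$$
The bracket belongs to $\mathcal D_m$, and the last sum has norm at most $\tau_m$. So (13) holds with $K=T$ for every $m$. In particular $\sigma(P)=\sigma(T)\subset[0,1]$.

### Every non-zero vector is detected

Let $x\in X_{\mathbb C}$ with $\|x\|=1$, and fix $k\ge1$. We claim that
$$\max_{\varphi\in\Phi_{k,m}}|\varphi(x)|\ge\theta_m\quad\text{for some }m\ge k.\tag{14}$$

Suppose not. Then $|\zeta_{k',n,j}(x)|<\theta_n$ whenever $k<k'\le n$. By (11), for $m\ge k$,
$$\|\Pi_{m,m}x\|\le\sum_{k'\le k}\ \sum_{j<N_{k'}}\Big\|\sum_{n\ge m}\zeta_{k',n,j}(x)\,w_{k',n,j}\Big\|+\sum_{n\ge m}2^{-n}.$$
The first term consists of a fixed finite number of tails of the convergent series (6). Thus $\Pi_{m,m}x\to0$.

For fixed $l$ and $m\ge\max(k,l)$ we also have $|\varphi_{l,m}(x)|<\theta_m$. By (8),
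$$|y_l(x)|\le\|y_l\|\,\|\Pi_{m,m}x\|+\theta_m+2^{-m}\longrightarrow0 .$$
So every $y_l$ vanishes on the real and imaginary parts of $x$. This contradicts (C2) and proves (14).

### Every non-zero vector is cyclic

Let $\mathcal M\subset X_{\mathbb C}$ be a closed $T$-invariant subspace containing a unit vector $x$. Given $k$, choose $m\ge k$ by (14), and then $q\in\mathcal Q_m$ by (12). Combining (13), (12) and (7),
$$\|q(T)x-t_k'\|\le(C+1)2^{-m}+2^{-m}+(C+1)2^{-k}.$$
Hence
$$\operatorname{dist}(t_k',\mathcal M)\le(2C+3)2^{-k}\qquad\text{for every }k.\tag{15}$$

Fix $l$. Only finitely many $e_i^*$ are non-zero at $d_l$, and each state carries at most one label $(k',n,j)$. So for all large $k$, every $g^*_{k',n,j}$ with $n\ge k$ vanishes at $d_l$. For these $k$ we have $\Pi_{k-1,k}d_l=0$.

It follows that $t_k'=d_l$ for infinitely many $k$, and (15) gives $d_l\in\mathcal M$. The $d_l$ are dense in $X$, so $\mathcal M=X_{\mathbb C}$.

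Thus $T$, and with it $P$, is transitive on $X_{\mathbb C}$. A non-trivial closed invariant subspace of $X$ would complexify to one of $X_{\mathbb C}$, so $P$ is also transitive on $X$. ∎

## 6. Proof of Corollary B

Let $P$ be given by Theorem A on $\ell^1$, with unit vectors $e_i$. Fix $c>\|P\|$ and put $K_t=\exp(t(P-c))$. These operators are positive, and $\|K_t\|<1$ for $t>0$. So $p_t(i,j)=(K_te_i)_j$ is the transition function of an absorbing chain with bounded rates.

Each $e_i$ is cyclic for $P$. Hence for all $i,j$ there is $n\ge0$ with $(P^ne_i)_j>0$, and so $p_t(i,j)>0$.

The operator $K=\exp(t(P-I))$ is a scalar multiple of $K_t$ and has spectrum in $[e^{-t},1]$. By the holomorphic functional calculus,
$$t(P-I)=-\sum_{n\ge1}\frac{(I-K)^n}{n},$$
with convergence in norm. Every closed $K_t$-invariant subspace is therefore $P$-invariant, and so trivial. ∎
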